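\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fs}{\mathsf F}
\newcommand{\Ws}{\mathsf W}
\newcommand{\Ss}{\mathsf S}
\newcommand{\M}{\mathsf M}
\newcommand{\n}{\mathbf n}
\newcommand{\WW}{\mathfrak W}
\newcommand{\EE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[The optimal space for lacunary series]{The optimal space for lacunary Fourier and Walsh-Fourier series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given $f\in L^1(\T)$, let $c_i$ be $2^i$ times the integral of $|f|$ over the set where $2^i<\log\log|f|\le 2^{i+1}$. We prove that the Fourier and Walsh-Fourier sums of $f$ converge almost everywhere along every lacunary sequence of any finite order whenever
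$$\sum_i c_i\log(\e+1/c_i)<\infty .$$
In both systems this is the exact condition on the distribution of $f$: if it fails, some rearrangement of $|f|$ has almost everywhere unbounded lacunary sums. In particular, the Walsh form of Konyagin's $L\log\log L$ conjecture is false. We also characterize the lacunary sequences for which the quadruple logarithm in Di Plinio's Walsh theorem is necessary. For all the others, it can be replaced by a logarithm iterated any number of times.
\end{abstract}
\maketitle

\section{Introduction and main results}

We identify $\T=\mathbb R/\Z$ with $[0,1)$ and put $\N=\{0,1,\dots\}$. Let $\eps_k(n)$ be the $k$-th binary digit of $n$, let $r_k$ be the Rademacher functions, and let $w_n=\prod_k r_k^{\eps_k(n)}$. For $f\in L^1(\T)$ and an increasing sequence $\n=\{n_j\}$ of positive integers, set
$$
\Fs_nf(x)=\sum_{|m|\le n}\widehat f(m)\e^{2\pi imx},\qquad \Ws_nf=\sum_{m<n}\langle f,w_m\rangle w_m,
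$$
and $\Fs^\star_\n f=\sup_{n\in\n}|\Fs_nf|$, $\Ws^\star_\n f=\sup_{n\in\n}|\Ws_nf|$. Including the term $m=n$ in $\Ws_n$ would affect none of the results.

Following Sj\"ogren and Sj\"olin \cite{SS}, we call $\n$ \emph{lacunary of order $N$}, with constant $\eta>0$, if there are sets $\{0\}=\Lambda_0\subset\dots\subset\Lambda_N\subset\N$ such that $\n\subset\Lambda_N$ and
\begin{equation}\label{succ}
|m-n|\ge\eta\dist(n,\Lambda_{l-1})\qquad\text{for all distinct }m,n\in\Lambda_l,\quad 1\le l\le N.
\end{equation}
Order one means $\inf n_{j+1}/n_j>1$, and the word \emph{lacunary} alone refers to this case. The sums of $N$ distinct powers of $3$ form a sequence of order $N$. It has about $(\log x)^N$ terms up to $x$, so for $N\ge2$ it is not a finite union of lacunary sequences.

As in \cite{DP}, $\log_kt$ is the $k$-fold iterated logarithm of $\e_k+t$, where $\e_0=1$ and $\e_k=\exp\e_{k-1}$. The rearrangement invariant space $\WW$ of \cite{DL,Lie12} has quasinorm
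$$
\|f\|_\WW=\inf\Big\{\sum_k\log_1(k)\,\|f_k\|_1\log_2\frac{\|f_k\|_\infty}{\|f_k\|_1}:\ f=\sum_kf_k\Big\},
$$
the series being absolutely convergent almost everywhere. For $i\in\N$ put
$$
h_i=\exp\exp(2^i),\quad c_i(f)=2^i\int_{\{h_i<|f|\le h_{i+1}\}}|f|,\quad \EE(f)=\sum_ic_i(f)\log_1\frac1{c_i(f)} .
$$
Thus $f\in L\log_2L$ exactly when $\sum c_i(f)<\infty$, and $\EE(f)$ is the entropy of this sequence. A \emph{rearrangement} of $|f|$ is a nonnegative function with the same distribution.

\begin{theorem}\label{main}
\textup{(a)} Let $\n$ be lacunary of order $N$ with constant $\eta$. Then $\Fs^\star_\n$ and $\Ws^\star_\n$ map $\WW$ into $L^{1,\infty}(\T)$, with norms depending only on $N,\eta$. For all $f\in\WW$, both $\Fs_{n_j}f$ and $\Ws_{n_j}f$ tend to $f$ almost everywhere.

\textup{(b)} A function $f\in L^1(\T)$ belongs to $\WW$ if and only if $\EE(f)<\infty$.

\textup{(c)} Let $f\in L^1(\T)$ and $\EE(f)=\infty$. For every increasing sequence $\n$, some rearrangement $g$ of $|f|$ satisfies $\Fs^\star_\n g=\infty$ almost everywhere. The same is true of $\Ws^\star_\n$ when $n_j=3^j$ or $n_j=(4^j-1)/3$.
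\end{theorem}

Hence, in either system, a rearrangement invariant class of integrable functions has almost everywhere convergent lacunary sums if and only if it is contained in $\WW$. For the classes $\varphi(L)=\{f\in L^1:\int\varphi(|f|)<\infty\}$ we obtain an explicit test, with no regularity assumption on $\varphi$.

\begin{corollary}\label{orlicz}
Let $\varphi:[0,\infty)\to[0,\infty)$ be nondecreasing, and put $\alpha_i=\inf\{\varphi(t)/(2^it):h_i<t\le h_{i+1}\}$. The Fourier \textup(resp.\ Walsh-Fourier\textup) sums of all $f\in\varphi(L)$ converge almost everywhere along all lacunary sequences if and only if
$$\sum_i\exp(-A\alpha_i)<\infty\quad\text{for some }A>0.$$
This holds for $\varphi(t)=t\log_2t\log_4t$, and fails if $\varphi(t)=o(t\log_2t\log_4t)$.
\end{corollary}

For $N=1$, part (a) is due to Do and Lacey \cite{DL} in the Walsh case and to Lie \cite{Lie12} in the Fourier case. Di Plinio \cite{DP} proved that $L\log_2L\log_4L\subset\WW$, which gives convergence on that space. Konyagin \cite{K2} had conjectured that $L\log_2L$ suffices, after proving divergence for $\varphi(t)=o(t\log_2t)$ in the Fourier case \cite{K1}.

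Lie \cite{Lie17} disproved the Fourier form of the conjecture. He showed that $L\log_2L\log_4L$ is the largest admissible Lorentz space under a regularity condition, and that the $\WW$ bound is attained on a family of step functions. His Open Problem B asks for a necessary and sufficient condition on a general rearrangement invariant space; Theorem \ref{main} provides one. In the Walsh case, the best negative result known to us is that of Goginava and Oniani \cite{GO}, again for $\varphi(t)=o(t\log_2t)$. They leave open the optimal class along all lacunary sequences, which we have just described, and raise the same question for individual sequences.

The answer for an individual sequence depends on its digits. Let
$$V(n)=\{k\in\N:\eps_k(n)\ne\eps_{k+1}(n)\}.$$
We borrow a word from the theory of Davenport-Schinzel sequences \cite{Niv}: a \emph{$(B,L)$-formation} consists of $B$ terms of $\n$ and $L$ disjoint intervals of integers, such that $V(n)$ meets each of the intervals for each of these terms $n$. We say that a lacunary sequence is of
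\begin{itemize}
\item \emph{type I} if there are $B,L$ such that, for every $s$, fewer than $B$ terms satisfy both $n\ge2^s$ and $\#(V(n)\cap[0,s))\ge L$;
\item \emph{type III} if it contains a $(B,L)$-formation for all $B,L$;
\item \emph{type II} otherwise.
\end{itemize}
Types I and III exclude each other. The sequence $2^j$ is of type I, and a sequence of type II is given in Section \ref{remarks}. The sequences $(4^j-1)/3$ and $3^j$ are of type III, because infinitely many of their terms share a string of low digits with as many changes as we please. (For $3^j$, every residue modulo $2^s$ that is congruent to $1$ modulo $8$ recurs.) Let $\log^*t$ be the least $k$ with $t\le\e_k$.

\begin{theorem}\label{types}
Let $\n$ be lacunary and $f\in L^1(\T)$.

\textup{(I)} If $\n$ is of type I, then $\Ws_{n_j}f\to f$ almost everywhere.

\textup{(II)} If $\n$ is of type II, then $\Ws_{n_j}f\to f$ almost everywhere whenever
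\begin{equation}\label{logstar}
\int_\T|f|\,\log_2(|f|)\,\log_1(\log^*|f|)<\infty ,
\end{equation}
in particular if $f\in L\log_2L\log_bL$ for some $b$. If $f\notin L\log_2L$, some rearrangement $g$ of $|f|$ has $\Ws^\star_\n g=\infty$ almost everywhere.

\textup{(III)} If $\n$ is of type III and $\EE(f)=\infty$, some rearrangement $g$ of $|f|$ has $\Ws^\star_\n g=\infty$ almost everywhere.
\end{theorem}

So the quadruple logarithm is needed precisely for type III. Part (I), and the existence of a divergent integrable function for the other types, are contained in the recent work of Weisz, Xie and Yang \cite{WXY}; we include a short proof of (I). For a general sequence of type II, we do not close the gap between \eqref{logstar} and $L\log_2L$.

Theorem \ref{main}(a) rests on the next estimate. For $N=1$ it is the Walsh bound of \cite{DP} and its Fourier analogue, derived in \cite{DP2} from \cite{Lie12}.

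\begin{theorem}\label{weakp}
If $\n$ is lacunary of order $N$ with constant $\eta$, then
$$\|\Fs^\star_\n f\|_{p,\infty}+\|\Ws^\star_\n f\|_{p,\infty}\lesssim_{N,\eta}\log_1(p')\|f\|_p,\qquad 1<p\le2 .$$
\end{theorem}

As in \cite{DP}, the logarithm comes from playing an exponential estimate against a polynomial loss in $L^2$. We obtain that loss from a Calder\'on-Zygmund decomposition of a square function, in the spirit of Tao and Wright \cite{TW}, and need no tiles. Our divergence examples take from Lie's multi-tower construction \cite{Lie17} the idea of stacking many Kolmogorov-type examples. We implement it with independent coins and random translates, in a form that covers both systems and arbitrary distributions. Riesz products serve the same purpose here as in \cite{GO,WXY}.

Throughout, $\M$ is the Hardy-Littlewood maximal operator in the Fourier case and the dyadic one in the Walsh case. The letter $\Ss$ stands for either $\Fs$ or $\Ws$. The leading digit $d(n)$ is defined by $2^{d(n)}\le n<2^{d(n)+1}$. Implied constants in upper bounds may depend on $N,\eta,B,L$.

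Section \ref{space} derives Theorem \ref{main}(a,b) and Corollary \ref{orlicz} from the other results. Sections \ref{tools} and \ref{upper} prove Theorem \ref{weakp}. Section \ref{lower} contains all the divergence statements, Section \ref{twotypes} the convergence statements of Theorem \ref{types}, and Section \ref{remarks} some complements.

\section{The space $\WW$ and the entropy condition}\label{space}

\subsection{Proof of Theorem \ref{main}(a)} For bounded $f$, use Theorem \ref{weakp} with $p'=2+\log(\|f\|_\infty/\|f\|_1)$. Then $\|f\|_p\le\e\|f\|_1$, so
$$\|\Ss^\star_\n f\|_{1,\infty}\lesssim\|f\|_1\log_2(\|f\|_\infty/\|f\|_1).$$
As in \cite{Lie12,DP}, the bound on $\WW$ follows from the log-convexity inequality $\|\sum u_k\|_{1,\infty}\lesssim\sum\log_1(k)\|u_k\|_{1,\infty}$ of \cite{Kal}. Convergence holds for bounded functions by the case $p=2$, and these are dense in $\WW$.

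\subsection{Proof of Theorem \ref{main}(b)} Let $\EE(f)<\infty$ and $f_i=f\one_{\{h_i<|f|\le h_{i+1}\}}$, the decomposition used in \cite{DP}. Distinguishing whether or not $\|f_i\|_1\ge1/h_{i+1}$, we find
$$\|f_i\|_1\log_2(\|f_i\|_\infty/\|f_i\|_1)\lesssim d_i:=c_i(f)+2^{-i}.$$
By subadditivity, $\sum d_i\log_1(1/d_i)<\infty$. The decreasing rearrangement of $(d_i)$ satisfies $d_k^*=O(1/k)$, whence $\sum d_k^*\log_1k<\infty$. Since $f-\sum f_i$ is bounded, $f\in\WW$. The converse follows from (a), (c) and the rearrangement invariance of $\WW$.

\subsection{Proof of Corollary \ref{orlicz}} We must decide when $\EE$ is finite on $\varphi(L)$. Suppose the series converges and $f\in\varphi(L)$. Then $\alpha_i\to\infty$ and $\sum\alpha_ic_i(f)\le\int\varphi(|f|)$. The inequality $c\log(1/c)\le A\alpha c+\e^{-A\alpha}$ gives $\EE(f)<\infty$.

Suppose the series diverges for all $A$. This remains true after replacing $\alpha_i$ by $\max(\alpha_i,1)$, which we do. Choose successive finite blocks $\Gamma_m$ of indices so that the numbers $c_i=\exp(-2^m\alpha_i)$, $i\in\Gamma_m$, satisfy $1\le\sum_{\Gamma_m}c_i\log(1/c_i)\le2$. Then $\sum_{\Gamma_m}\alpha_ic_i\le2^{1-m}$. Pick $t_i\in(h_i,h_{i+1}]$ with $\varphi(t_i)\le2^{i+1}\alpha_it_i$. Let $f$ take the values $t_i$ on disjoint sets of measure $2^{-i}c_i/t_i$, and vanish elsewhere. Then $f\in\varphi(L)$ and $\EE(f)=\infty$. The last assertion holds because $\log_2t\log_4t\sim2^i\log_1i$ on $(h_i,h_{i+1}]$.

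\section{An exponential estimate and a square function}\label{tools}

In both systems, $\Pi_\omega$ is the projection on the frequencies in $\omega$. Let $E_k$ be the conditional expectation on dyadic intervals of length $2^{-k}$, with $E_\infty$ the identity, and let $\Delta_k=E_{k+1}-E_k$. In the Walsh case put
$$T_n=\sum_k\eps_k(n)\Delta_k,\qquad T_n^\star u=\sup_{a<b}\Big|\sum_{a\le k<b}\eps_k(n)\Delta_ku\Big| .$$
With $n^{(a)}=2^a\lfloor2^{-a}n\rfloor$, we have the classical identity
\begin{equation}\label{ident}
w_n\sum_{a\le k<b}\eps_k(n)\Delta_k(w_nf)=\Pi_{[n^{(b)},n^{(a)})}f .
\end{equation}
In particular $\Ws_nf=w_nT_n(w_nf)$. If $\omega\ni n$ is a dyadic interval of length $2^k$, then $\Pi_\omega f=w_nE_k(w_nf)$, so $|\Pi_\omega f|\le\M f$. In the Fourier case put, for every $n$,
$$T_n^\star u(x)=\sup_{0<a<b\le1/2}\Big|\int_{a<|t|<b}u(x-t)\frac{dt}t\Big| .$$
Write $\chi_n$ for $w_n$ or $\e^{2\pi inx}$, and $\mathcal C_nf=T_n^\star(\overline{\chi_n}f)$. For real $f$, in both cases,
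\begin{equation}\label{dom}
|\Ss_nf|\lesssim\mathcal C_nf+\|f\|_1 .
\end{equation}

The operators $T_n^\star$ have weak type $(p,p)$ uniformly in $n$ and $1\le p\le2$, and their $L^q$ norm is $O(q)$ for $q\ge2$; see \cite{Bur,Gra}. Chebyshev's inequality in $L^q$ therefore gives
\begin{equation}\label{exp}
|\{T_n^\star u>Cqm\}|\le2^{-q}m^{-2}\|u\|_2^2\qquad\text{if }|u|\le m,\ q\ge2 .
\end{equation}

We need two standard inequalities for $1<p\le2$, with a constant $P=(p')^C$. For arbitrary intervals $\omega_j$ and points $a_j\in\N$,
\begin{align}
\|(\Pi_{\omega_j}f_j)_j\|_{L^p(\ell^2)}&\le P\|(f_j)\|_{L^p(\ell^2)},\label{riesz}\\
\|(\Pi_{a_j\pm[2^k,2^{k+1})}f_j)_{j,k,\pm}\|_{L^p(\ell^2)}&\le P\|(f_j)\|_{L^p(\ell^2)}.\label{LP}
\end{align}
In the Fourier case these are the $\ell^2$-valued Riesz and Littlewood-Paley inequalities \cite{Gra}, applied after modulating each $f_j$.

In the Walsh case, \eqref{riesz} follows from \eqref{ident} and the Hilbert space valued bound for martingale transforms \cite{Bur}. For \eqref{LP}, apply the $\ell^2$-valued Paley inequality, conjugated by Walsh functions, twice. First split $\N\setminus\{a\}$ into maximal dyadic intervals $S$. In each $S$, take the dyadic subinterval $S'$ nearest to $a$ whose length is the largest power of two not exceeding $\dist(a,S)$, and split $S$ into $S'$ and the maximal dyadic subintervals disjoint from $S'$. Each resulting piece has length comparable to its distance from $a$. So it meets $O(1)$ of the intervals $a\pm[2^k,2^{k+1})$, and conversely. Now use \eqref{riesz}.

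The next lemma is a quantitative form of the iteration in \cite{SS}. For $n\in\Lambda_l\setminus\Lambda_{l-1}$, write $\delta_n=\dist(n,\Lambda_{l-1})$.

\begin{lemma}\label{square}
Fix $1\le l\le N$, and intervals $\omega_n\subset[n-\delta_n/2,n+\delta_n/2]$ for $n\in\Lambda_l\setminus\Lambda_{l-1}$. Then $\|(\Pi_{\omega_n}f)_n\|_{L^p(\ell^2)}\le(p')^{C(N,\eta)}\|f\|_p$ for $1<p\le2$.
\end{lemma}

\begin{proof}
Partition the frequencies $\xi\notin\Lambda_l$ into intervals according to the nearest point $a\in\Lambda_l$ (ties go to the left), the sign of $\xi-a$, and the $k$ with $2^k\le|\xi-a|<2^{k+1}$. Call this partition $\mathcal J_l$, and put $G_lf=(\sum_{\omega\in\mathcal J_l}|\Pi_\omega f|^2)^{1/2}$. By \eqref{LP}, $\|G_0f\|_p\le P\|f\|_p$.

An interval $\omega\in\mathcal J_l$ is no longer than its distance to $\Lambda_{l-1}$, so it is covered by $O(1)$ intervals $\omega'\in\mathcal J_{l-1}$. By \eqref{succ}, each $\omega'$ contains $O(1)$ points of $\Lambda_l$. Hence only $O(1)$ points $a$ are associated with the $\omega$ that meet a given $\omega'$. Since
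$$\Pi_{\omega\cap\omega'}f=\Pi_\omega\Pi_{a\pm[2^k,2^{k+1})}\Pi_{\omega'}f,$$
\eqref{riesz} and \eqref{LP}, with $j=(\omega',a)$, give $\|G_lf\|_p\lesssim P^2\|G_{l-1}f\|_p$.

Finally, $\dist(\cdot,\Lambda_{l-1})\sim\delta_n$ on $\omega_n$. Thus $\omega_n$ is covered by $O(1)$ members of $\mathcal J_{l-1}$, and by \eqref{succ} each member meets $O(1)$ of the $\omega_n$. By \eqref{riesz}, the norm in the statement is $\lesssim P\|G_{l-1}f\|_p$.
\end{proof}

\section{Proof of Theorem \ref{weakp}}\label{upper}

By \eqref{dom}, it suffices to prove the bound for $\sup_{n\in\Lambda_l}\mathcal C_nf$ by induction on $l$. The case $l=0$ is the weak type of $T_0^\star$. Let $l\ge1$, let $n$ range over $\Lambda_l\setminus\Lambda_{l-1}$, and choose $n'\in\Lambda_{l-1}$ with $|n-n'|=\delta_n$.

\subsection{Removing one generation} We define functions $g_n$, linear in $f$, such that
\begin{equation}\label{step}
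\mathcal C_nf\le\mathcal C_{n'}f+T_n^\star g_n+C\M f .
\end{equation}

In the Walsh case, let $2^{k_n}\le\max(1,\delta_n/2)<2^{k_n+1}$ and $g_n=E_{k_n}(w_nf)$. The terms $k<k_n$ of a sum \eqref{ident} contribute at most $T_n^\star g_n$. If $a\ge k_n$, then $n^{(a)}$ and $(n')^{(a)}$ are multiples of $2^a$ at distance $O(2^a)$. So for $k_n\le a<b$, the projections \eqref{ident} for $n$ and $n'$ differ by $O(1)$ projections on dyadic intervals. This proves \eqref{step}.

In the Fourier case, fix a Schwartz function $\psi$ with $\int\psi=1$ and $\widehat\psi$ supported in $[-1,1]$. Put $\rho=\delta_n/2$, $\psi_\rho=\rho\psi(\rho\,\cdot)$ and $g_n=\psi_\rho*(\overline{\chi_n}f)$. Split a truncated integral at $|t|=1/\rho$. On $|t|<1/\rho$, replacing $n$ by $n'$ costs $O(\M f)$, because $|\chi_n(t)-\chi_{n'}(t)|\lesssim\rho|t|$. For $a\ge1/\rho$, the kernel $K_a=t^{-1}\one_{|t|>a}$ satisfies
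$$|K_a-K_a*\psi_\rho|(t)\lesssim a^{-1}(1+|t|/a)^{-2}.$$
So on $|t|>1/\rho$, replacing $\overline{\chi_n}f$ by $g_n$ also costs $O(\M f)$. This proves \eqref{step}.

In both cases $|g_n|\lesssim\M\Pi_{\omega_n}f$, with $\omega_n$ as in Lemma \ref{square}. The Fefferman-Stein inequality in $L^p(\ell^2)$ holds with constant $O(p')$. Hence $G=(\sum_n|g_n|^2)^{1/2}$ satisfies
$$\|G\|_p\le K\|f\|_p,\qquad K=(p')^{C(N,\eta)}\ge2 .$$
By \eqref{step} and homogeneity, it remains to show that
\begin{equation}\label{goal}
|\{\sup_nT_n^\star g_n>C\log K\}|\lesssim\|f\|_p^p .
\end{equation}

\subsection{Proof of \eqref{goal}} The set $\Omega=\{\M(|f|+G/K)>1\}$ has measure $\lesssim\|f\|_p^p$, and we may assume $|\Omega|<1/2$. Decompose it into maximal dyadic intervals $I$ in the Walsh case, and into Whitney intervals $I$, with $|I|\sim\dist(I,\Omega^c)$, in the Fourier case. Let $u_n$ equal $g_n$ off $\Omega$, and equal the mean of $g_n$ on each $I$.

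We have $|g_n|\lesssim\M f\le1$ off $\Omega$. The mean of $|g_n|$ over each $I$ is also $O(1)$. In the Walsh case this follows from $|g_n|\le E_{k_n}|f|$. In the Fourier case, take $x_I\notin\Omega$ at distance $O(|I|)$ from $I$. The mean is at most the value at $x_I$ of the convolution of $|f|$ with two even decreasing kernels of bounded integral, so it is $O(\M f(x_I))$.

Moreover, $G\le K$ off $\Omega$, and the mean of $G$ over each $I$ is $O(K)$. Therefore
$$|u_n|\lesssim1,\qquad\sum_n\|u_n\|_2^2\lesssim K^{2-p}\|G\|_p^p+K^2|\Omega|\lesssim K^2\|f\|_p^p .$$
Summing \eqref{exp} over $n$, with $q\ge2$ such that $q\sim\log K$ and $2^q\ge K^2$, proves \eqref{goal} for the functions $u_n$.

The difference $g_n-u_n$ is supported in $\Omega$, and on each $I$ it has integral zero and $L^1$ norm $O(|I|)$. In the Walsh case, $T_n^\star(g_n-u_n)=0$ off $\Omega$. In the Fourier case, for $x\notin\Omega$ and uniformly in $n$,
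$$T_n^\star(g_n-u_n)(x)\lesssim1+\sum_I\frac{|I|^2}{\dist(x,I)^2}.$$
The term $1$ accounts for the at most four intervals cut by a truncation. The last sum has integral $O(|\Omega|)$ over $\Omega^c$. This proves \eqref{goal} and the theorem.

\section{Proof of the divergence statements}\label{lower}

\begin{proposition}\label{construct}
For every $\delta\in(0,1)$ there are $i_0\ge5$ and $S_0$ with the following property. Let $\Gamma$ be a finite set of integers $i\ge i_0$. Let $c_i>0$ and integers $1\le\ell_i\le i+1$, $i\in\Gamma$, satisfy
$$2^{\ell_i-1}c_i\le1,\qquad\sum_{i\in\Gamma}c_i\ell_i\ge S_0 .$$
In the Fourier case, let $\n$ be any increasing sequence. In the Walsh case, let $\n$ be lacunary, and either of type III, or of type II with all $\ell_i=1$. Then there are functions $F_i$ on $\T$ with
\begin{equation}\label{Fi}
0\le F_i\le2^{-i}h_i,\qquad\int F_i=2^{-i}c_i,
\end{equation}
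such that $F=\sum_iF_i$ satisfies $|\{\Ss^\star_\n F>1/\delta\}|>1-C\delta$, with $C$ absolute.
\end{proposition}

\subsection{Slots and coins} Put $t_i=2^{i-5}$, $M_i=2^{2^i}$ and $D=\lceil1/\delta\rceil$. Take $i_0$ so large that, for $i\ge i_0$,
\begin{equation}\label{mu}
\mu_i:=D\prod_{j\in\Gamma,\,j\le i}\ell_j4^{t_j}\le D\,(i+1)!\,16^{t_i}\le M_i^{1/2}.
\end{equation}
We make a list of items of two kinds, \emph{slots} and \emph{coins}. It consists of one \emph{stage} for each $i\in\Gamma$, in decreasing order of $i$. Stage $i$ consists of \emph{rounds} numbered $0,\dots,\ell_i-1$, each made of $t_i$ slots, with one coin between consecutive rounds. Let $R$ be the length of the list, and let $\Xi$ be an ordered set with $D\prod_{i\in\Gamma}\ell_i4^{t_i}$ elements. We realize the list on a probability space $\mathbb X$.

\emph{Walsh case.} Here $\mathbb X=\T$, and $\Xi\subset\n$ has distinct leading digits, all at least $s$ for some $s$. A coin is a function $r_k$, the same for all $n\in\Xi$, and shows heads when $r_k=1$. A slot is a pair $(r_k,r_{k+1})$ with $k\in V(n)$, and may depend on $n$. For each $n$, the items must use disjoint digits below $s$, in the order of the list.

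Such a choice exists. Only boundedly many terms share a leading digit, so it suffices to find arbitrarily many suitable terms. For type III, take a formation with intervals $J_1<\dots<J_{2R+1}$. Choose the digit $k$ of the $\nu$-th item in $J_{2\nu-1}$, and put $s=\min J_{2R+1}$. For type II there are no coins. Negate the definition of type I with $L=2R$, and use every second point of $V(n)\cap[0,s)$.

\emph{Fourier case.} Here $\mathbb X=\T^R$, with one coordinate for each item. A coin shows heads when its coordinate is in $[0,1/2)$. Order the frequencies of a torus by declaring $m>0$ when its last nonzero coordinate is positive. Let $\mathcal H$ be the multiplier $-i\operatorname{sign}(m)$ for this order, and put $T_n=\mathcal H$ for all $n\in\Xi$.

For each $n\in\Xi$ and each slot $\nu$, we choose at random a set $A=A_{n,\nu}$ and a function $\phi=\phi_{n,\nu}$, both depending only on the variables of that slot, with
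\begin{equation}\label{block}
|\phi|\le1,\qquad\int\phi=0,\qquad\phi=0\ \text{ and }\ T_n\phi\ge\tfrac16\ \text{ on }A .
\end{equation}
The choices are independent, and any fixed point lies in $A$ with probability $1/4$. In the Walsh case, take random signs $\sigma,\sigma'$ and put
$$A=\{r_k=\sigma,\ r_{k+1}=\sigma'\},\qquad\phi=\tfrac12\big(\eps_k(n)-\eps_{k+1}(n)\big)\sigma r_k(1-\sigma'r_{k+1}).$$
Then $T_n\phi=1/2$ on $A$. In the Fourier case, apply one random rotation to $A=[0,\frac14)$ and $\phi=\one_{[3/4,1)}-\one_{[1/2,3/4)}$. Before the rotation, for $x\in A$,
$$\mathcal H\phi(x)=\int_{1/2}^{3/4}\big(\cot\pi(y-x)-\cot\pi(y+\tfrac14-x)\big)\,dy\ge\frac\pi{16}>\frac16 .$$

In both cases, $T_n$ multiplies a character by a number determined by the last variable on which it depends and its frequency in that variable. Let $U$ and $U'$ be bounded functions of the variables before and after the slot, respectively. Then $T_n(U\phi U')=U(\int U')T_n\phi+U\phi\,T_n(U'-\int U')$, and so
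\begin{equation}\label{factor}
T_n(U\phi U')=U\Big(\int U'\Big)T_n\phi\qquad\text{on }A .
\end{equation}

\subsection{The model functions} Let $l_i(x)\in\{0,\dots,\ell_i-1\}$ be the number of coins of stage $i$ showing heads before the first tail. Put
$$X_i=2^{l_i}c_i\le1,\qquad b_i=2^{-i}c_i\prod_{\text{coins of stage }i}\big(2\cdot\one_{\text{heads}}\big).$$
Then $0\le b_i\le2^{-i}$ and $\int b_i=2^{-i}c_i$. The $X_i$ are independent, and $\int X_i=c_i(\ell_i+1)/2$. Thus $X=\sum X_i$ has mean $S\ge S_0/2$ and variance at most $S$, so
\begin{equation}\label{cheb}
|\{X<S/2\}|\le4/S .
\end{equation}

Give each $n\in\Xi$ a \emph{schedule} $(\lambda_i(n))_{i\in\Gamma}$ with $0\le\lambda_i(n)<\ell_i$, using every schedule exactly $D\prod4^{t_i}$ times. The slots in round $\lambda_i(n)$ of stage $i$ are called \emph{active} for $n$. Say that $n$ \emph{passes} stage $i$ at $x$ if $l_i(x)=\lambda_i(n)$ and $x\in A_{n,\nu}$ for all active slots $\nu$ of that stage. Let $Q_n$ be the set where $n$ passes all stages, and $Q_{n,i}$ the set where it passes all stages $j>i$. Define
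$$\gamma_{n,i}=\one_{Q_{n,i}}\sum_\nu\phi_{n,\nu}\prod_{\nu'<\nu}\one_{A_{n,\nu'}},$$
where $\nu,\nu'$ run over the active slots of stage $i$. By \eqref{block}, the summands have disjoint supports. Hence $|\gamma_{n,i}|\le\one_{Q_{n,i}}$, and $\gamma_{n,i}=0$ on $Q_n$.

Apply \eqref{factor} to each of the $t_i$ summands of $b_i\gamma_{n,i}$. On $Q_n$, exactly $l_i$ coins of stage $i$ precede the slot, and they all show heads. The factors of $b_i$ that follow the slot have a product of mean one. We obtain
\begin{equation}\label{gain}
T_n(b_i\gamma_{n,i})\ge\tfrac16\,t_i2^{-i}X_i=X_i/192\qquad\text{on }Q_n .
\end{equation}

We now fix the random choices. For a given $x$, the events $x\in Q_n$ for the labels with schedule $(l_i(x))$ are independent, and each has probability $\prod4^{-t_i}$. So $x\notin\bigcup Q_n$ with probability at most $\e^{-D}\le\delta$. Likewise, $Z_i(x)=\sum_n\one_{Q_{n,i}}(x)$ is binomial with mean $\mu_i\ge1$, so $\mathbb EZ_i(x)^2\le2M_i$ by \eqref{mu}. Put
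$$\gamma'_{n,i}=\gamma_{n,i}\one_{\{Z_i\le M_i\}},\qquad g_n=\sum_ib_i\gamma'_{n,i},\qquad Y=\sup_n\Big|T_n\Big(g_n-\sum_ib_i\gamma_{n,i}\Big)\Big| .$$
Each $T_n$ is a contraction on $L^2$. Bounding the supremum by an $\ell^2$ sum, separately for each $i$, gives
$$\|Y\|_2\le\sum_i2^{-i}\Big(\int Z_i\one_{\{Z_i>M_i\}}\Big)^{1/2}\le\sum_i2^{-i}\Big(\int Z_i^2/M_i\Big)^{1/2}.$$
Hence $\mathbb E\|Y\|_2\le1$. By Fubini's theorem and Markov's inequality, we can fix an outcome with $|\mathbb X\setminus\bigcup Q_n|\le3\delta$ and $\|Y\|_2\le3$.

Take $S_0$ large in terms of $\delta$. By \eqref{cheb} and \eqref{gain}, for all $x$ outside a set of measure $O(\delta)$ there is $n=n(x)\in\Xi$ with
\begin{equation}\label{model}
x\in Q_n,\qquad T_ng_n(x)\ge10\,\delta^{-2}.
\end{equation}

\subsection{Riesz products} In the Walsh case put $\zeta_n=w_n$. In the Fourier case, append coordinates $(y_n)_{n\in\Xi}$ to $\T^R$, extend the order and $\mathcal H$ to the larger torus, and put $\zeta_n=\cos2\pi y_n$. Define
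$$F_i=b_i\prod_{n\in\Xi}(1+\gamma'_{n,i}\zeta_n),\qquad P_n=\sum_ib_i\gamma'_{n,i}\prod_{m<n}(1+\gamma'_{m,i}\zeta_m).$$
At each point, at most $M_i$ factors of $F_i$ differ from $1$, and $2^{M_i}\le h_i$. Each $\zeta_n$ has conditional mean zero given $b_i$, all the $\gamma'_{m,i}$ and the preceding $\zeta_m$. Therefore \eqref{Fi} holds.

We have $F=\sum_ib_i+\sum_nP_n\zeta_n$. The partial sums $F^{<n}=\sum_ib_i+\sum_{m<n}P_m\zeta_m$ form a nonnegative martingale of mean at most $1$. So $\max_nF^{<n}\le1/\delta$ outside a set of measure $\delta$.

Expanding the products, $P_n-g_n$ is a sum of terms $U\cdot\zeta_{m_1}\cdots\zeta_{m_q}$ with $q\ge1$. Here $U$ vanishes on $Q_n$ and depends only on the first $s$ digits, or on the first $R$ coordinates. The operator $T_n$ acts on such a term through its second factor. Consequently
\begin{equation}\label{PQ}
P_n=0\quad\text{and}\quad T_nP_n=T_ng_n\qquad\text{on }Q_n .
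\end{equation}

In the Walsh case, $P_mw_m$ has spectrum in $[2^{d(m)},2^{d(m)+1})$. Hence
$$\Ws_nF=F^{<n}+w_nT_nP_n ,$$
and the proposition follows from \eqref{model} and \eqref{PQ}.

In the Fourier case, let $\mathbf e_n$ be the frequency of $\e^{2\pi iy_n}$. Let $\mathcal S_n$ be the projection on the frequencies $m$ with $-\mathbf e_n\le m\le\mathbf e_n$. Then
$$\mathcal S_nF=F^{<n}+\tfrac12\Big(P_n+\int P_n\Big)\cos2\pi y_n+\tfrac12(\mathcal HP_n)\sin2\pi y_n,$$
and $|\int P_n|\le1$. Since $n(x)$ does not depend on $y$, we have $|\sin2\pi y_{n(x)}|\ge\delta$ outside a set of measure $\delta$. By \eqref{model} and \eqref{PQ}, $\max_n|\mathcal S_nF|\ge3/\delta$ outside a set of measure $O(\delta)$.

We return to the circle by the transference used by Bourgain \cite{Bou}. Replace all $F_i$ by Fej\'er means of a common high order. This preserves \eqref{Fi}. By $L^2$ convergence, the open set $O=\{\max_n|\mathcal S_nF|>1/\delta\}$ has measure greater than $1-C\delta$.

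Let $\pi(x)=(\xi_1x,\xi_2x,\dots)$, where $\xi_1<\xi_2<\cdots$ are terms of $\n$, one for each coordinate. If the ratios $\xi_{j+1}/\xi_j$ are large, the map $m\mapsto m\cdot\xi$ preserves order on the finitely many frequencies involved. Then $F_i\circ\pi$ satisfies \eqref{Fi}, and $(\mathcal S_nF)\circ\pi=\Fs_{\xi_j}(F\circ\pi)$, where $j$ is the position of $y_n$. As the ratios tend to infinity, the image of Lebesgue measure under $\pi$ tends weakly to Haar measure. So eventually $|\pi^{-1}(O)|>1-C\delta$. This proves Proposition \ref{construct}.

\subsection{Prescribing the distribution} We now prove Theorem \ref{main}(c) and the divergence statements of Theorem \ref{types}. Their hypotheses supply data for Proposition \ref{construct} with $c_i\le c_i(f)$, for every $\delta$ and with $\min\Gamma$ as large as we wish:
\begin{itemize}
\item If $\sum c_i(f)=\infty$, take $c_i=\min(1,c_i(f))$ and $\ell_i=1$.
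\item If $\sum c_i(f)<\infty=\EE(f)$, use the indices with $2^{-i}\le c_i(f)\le1$. Take $c_i=c_i(f)$ and the largest $\ell_i$ with $2^{\ell_i-1}c_i\le1$. The other indices contribute a finite amount to $\EE(f)$, so $\sum c_i\ell_i=\infty$.
\end{itemize}

The set $\mathcal R$ of rearrangements of $|f|$ is closed in $L^1$. Its subsets
$$\mathcal U_m=\{g\in\mathcal R:|\{\Ss^\star_\n g>m\}|>1-1/m\}$$
are open. By Baire's theorem, it suffices to prove that each is dense.

Fix $g\in\mathcal R$. Take $\lambda=h_j$ so large that $u=g\one_{\{g>\lambda\}}$ has $\|u\|_1<1/2$, as small as desired. Given $\delta$, apply Proposition \ref{construct} with $\min\Gamma\ge j$. For $i\in\Gamma$, choose $D_i\subset\{h_i<g\le h_{i+1}\}$ with $\int_{D_i}g=\int F_i$, so that $|D_i|\le\int F_i/h_i$. Let $D_0=\{g>\lambda\}\setminus\bigcup_{i\in\Gamma}D_i$, and put $\kappa=\int_{D_0}g\le1$.

We approximate $F+\kappa$ weakly by rearrangements of $u$, as in the classical theory of majorization \cite{Ryff}. In each dyadic interval $J$ of length $2^{-k}$, place on disjoint sets the following functions:
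\begin{itemize}
\item for each $i\in\Gamma$, one whose distribution is that of $g|_{D_i}$ multiplied by $\int_JF_i/\int F_i$;
\item one whose distribution is that of $g|_{D_0}$ multiplied by $|J|$.
\end{itemize}
By \eqref{Fi}, they occupy measure at most $|J|(\sum_{i\in\Gamma}2^{-i}+1/2)\le|J|$. Extending by zero, we get a rearrangement $u'$ of $u$ with $\int_Ju'=\int_J(F+\kappa)$ for all $J$. As $k\to\infty$, every Fourier or Walsh coefficient of $u'$ tends to that of $F+\kappa$. So for large $k$,
$$|\{\Ss^\star_\n u'>1/\delta-2\}|>1-C\delta .$$

Let $H=\{u>0\}$ and $H'=\{u'>0\}$. Define $g'=u'$ on $H'$ and $g'=g$ off $H\cup H'$. On $H\setminus H'$, give $g'$ the distribution of $g$ on $H'\setminus H$. Then $g'\in\mathcal R$, $\|g'-g\|_1\le4\|u\|_1$, and $0\le g'-u'\le\lambda$. The full maximal partial sum operators are bounded on $L^2$ \cite{Car,Bil}, so
$$|\{\Ss^\star_\n(g'-u')>\delta^{-1/2}\}|\lesssim\lambda^2\delta .$$
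Thus $g'\in\mathcal U_m$ if $\delta$ is small enough, and density follows.

\section{Convergence for sequences of types I and II}\label{twotypes}

Splitting $\n$ into finitely many subsequences, we may assume that the leading digits are distinct. Put $g_n=E_{d(n)}(w_nf)$. Then
\begin{equation}\label{gn}
|\Ws_nf|\le|T_ng_n|+2\M f,\quad|g_n|=|\Delta_{d(n)}f|,\quad|E_kg_n|\le E_{\min(k,d(n))}|f| .
\end{equation}
If $V(n)$ misses $[a,b)$, then $\eps_k(n)$ is constant there. The sum of $\eps_k(n)\Delta_kg_n$ over $[a,b)$ then telescopes, and is at most $2\M f$ in absolute value. We also use that a nonnegative dyadic martingale at most doubles in one step.

\subsection{Type I} Let $s_n$ be the least $s$ with $\#(V(n)\cap[0,s))\ge L$. The terms $k<s_n$ of $T_ng_n$ contribute $O(\M f)$. So we need only consider $n$ with $s_n<d(n)$. The intervals $[s_n,d(n)]$ overlap at most $B$ times.

Let $\|f\|_1\le1$, let $\tau$ be the first $k$ with $E_k|f|>1$, and put $z_n=\one_{\{s_n<\tau\}}(E_\tau-E_{s_n})g_n$. On $\{\tau=\infty\}$, the remaining terms of $T_ng_n$ add up to $T_nz_n$. We have $\|z_n\|_2\le\|\one_{\{s_n<\tau\}}E_\tau g_n\|_2$. By \eqref{gn}, $|E_\tau g_n|\le2$ everywhere, and $|E_\tau g_n|=|\Delta_{d(n)}E_\tau f|$ where $\tau>d(n)$. Hence
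$$\sum_n\|T_nz_n\|_2^2\le\|E_\tau f\|_2^2+4B|\{\tau<\infty\}|\lesssim\|f\|_1 .$$
So $\Ws^\star_\n$ has weak type $(1,1)$, which proves Theorem \ref{types}(I).

\subsection{Type II} We first show that exponentially many blocks can be added with no loss from log-convexity.

\begin{proposition}\label{blocks}
Suppose that $\n$ contains no $(B,L)$-formation. Let $a$ be a large integer and $f=\sum_{a\le i<2^a}f_i$, with $\|f_i\|_\infty\le h_{i+2}$. Then
$$|\{\Ws^\star_\n f>C\}|\lesssim c+2^{-a},\qquad c=\sum_i2^i\|f_i\|_1 .$$
\end{proposition}

\begin{proof}
We may assume $c\le1$. Put $\beta_i=2^i|f_i|$, $\beta=\sum\beta_i$, $K_i=\log h_{i+2}$, and
$$g_{n,i}=E_{d(n)}(w_nf_i),\qquad G_i=\Big(\sum_n|g_{n,i}|^2\Big)^{1/2}.$$
By \eqref{gn} and Paley's inequality with $p'=K_i$, we have $\|G_i\|_1\lesssim K_i\|f_i\|_p\lesssim K_i$.

Let $\tau$ be the first $k$ such that $E_k\beta>1$, or $E_kG_i>K_i^2$ for some $i$. Then $|\{\tau<\infty\}|\lesssim c+2^{-a}$. Since $a$ is large, $\tau\ge1$. Thus for $k\le\tau$,
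\begin{equation}\label{stopped}
E_k\beta\le2,\qquad E_kG_i\le2K_i^2,\qquad|E_kg_n|\le2^{1-a}.
\end{equation}

\emph{There are few epochs.} Let $\tau_0=0$. Let $\tau_{\nu+1}$ be the minimum of $\tau$ and the first $k>\tau_\nu$ with $\max_i|E_k\beta_i-E_{\tau_\nu}\beta_i|>2^{-a}$. Put $R=8^a$, and call the intervals $[\tau_\nu,\tau_{\nu+1})$, $\nu<R$, \emph{epochs}. By orthogonality of martingale increments,
$$R\,4^{-a}|\{\tau_R<\tau\}|\le\sum_i\|E_\tau\beta_i\|_2^2\le\|E_\tau\beta\|_2^2\le2 .$$
Hence $\tau_R=\infty$ outside a set of measure $O(c+2^{-a})$.

\emph{Each epoch contributes $O(1)$.} Put
$$m_{i,\nu}=E_{\tau_\nu}\beta_i+2^{-a},\qquad v_{n,i,\nu}=(E_{\tau_{\nu+1}}-E_{\tau_\nu})g_{n,i}.$$
Then $\sum_im_{i,\nu}\le3$. The function $v_{n,i,\nu}$ vanishes where $d(n)\le\tau_\nu$. Elsewhere, the last inequality of \eqref{gn} involves only times in $[\tau_\nu,\tau_{\nu+1}]$. So $u_n=2^iv_{n,i,\nu}/m_{i,\nu}$ satisfies $|u_n|\le3$. By \eqref{stopped}, $\sum_n|u_n|^2\le16\cdot4^{i+a}K_i^4$. Since $m_{i,\nu}$ is determined at time $\tau_\nu$, we have $T_nv_{n,i,\nu}=2^{-i}m_{i,\nu}T_nu_n$.

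Apply \eqref{exp} with $q=C2^i$, and sum over $n$ and $\nu$. Outside a set of measure $\lesssim R\,2^{-q}4^{i+a}K_i^4\le2^{-i}$, we get
\begin{equation}\label{epoch}
|T_nv_{n,i,\nu}|\lesssim m_{i,\nu}\qquad\text{for all }n,\nu .
\end{equation}
Now sum over $i$. Outside a set of measure $O(2^{-a})$, every epoch contributes $O(1)$ to every $T_ng_n$.

\emph{Few terms meet many epochs.} Let $\sigma_n$ be the right endpoint of the $L$-th epoch that meets $V(n)$, or $\tau_R$ if there is no such epoch. This is a stopping time. The interval $[0,\sigma_n)$ consists of at most $L$ epochs that meet $V(n)$, and at most $L+1$ runs of epochs that miss it. Using \eqref{epoch} for the former, and telescoping and \eqref{stopped} for the latter, we see that $[0,\sigma_n)$ contributes $O(1)$ to $T_ng_n$.

Where $\tau_R=\infty$, the rest of $T_ng_n$ is $T_nz_n$, with $z_n=(E_{\tau_R}-E_{\sigma_n})g_n$. By \eqref{stopped}, $|z_n|\le2^{2-a}$. Also $z_n$ vanishes unless $V(n)$ meets $L$ epochs. There is no $(B,L)$-formation, so at each point at most $B\binom RL$ of the $z_n$ are nonzero. By \eqref{exp},
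$$\sum_n|\{|T_nz_n|>Cq2^{-a}\}|\le2^{-q}B\,8^{aL}\le2^{-a}$$
for a suitable $q\lesssim a$. Since $a2^{-a}\le1$, and $\M f\le1$ where $\tau=\infty$, the proposition follows from \eqref{gn}.
\end{proof}

Now let $f$ satisfy \eqref{logstar}. Take $a_0$ large and $a_{t+1}=2^{a_t}$. Let $f^{(t)}$ be the part of $f$ where $h_{a_t}<|f|\le h_{a_{t+1}}$, and put $C_t=\sum_{a_t\le i<a_{t+1}}c_i(f)$. On that set $\log^*|f|\gtrsim t$, so $\sum C_t\log_1t<\infty$.

For $t\ge1$ and $t^{-2}\le\lambda\le1$, Proposition \ref{blocks} applies to $f^{(t)}/\lambda$, because $t^2h_{i+1}\le h_{i+2}$ for $i\ge a_t$. It gives $|\{\Ws^\star_\n f^{(t)}>C\lambda\}|\lesssim C_t/\lambda+2^{-a_t}$. Integrating in $\lambda$,
$$\int\min(\Ws^\star_\n f^{(t)},C)\lesssim t^{-2}+C_t\log_1t+2^{-a_t}.$$
The right side is summable, so $\sum_t\Ws^\star_\n f^{(t)}<\infty$ almost everywhere. Convergence holds for the bounded function $f-\sum_{t\ge t_0}f^{(t)}$. Letting $t_0\to\infty$ proves it for $f$, and completes the proof of Theorem \ref{types}.

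\section{Remarks and complements}\label{remarks}

\subsection{Sharpness of Theorem \ref{weakp}} Fix a small $\delta$, and apply Proposition \ref{construct} with $c_j=\ell_j=1$ on $\lceil S_0\rceil$ consecutive indices starting at $i$. Then $\|F\|_1\sim2^{-i}$, $\|F\|_\infty\le h_{i+\lceil S_0\rceil}$, and $\Ss^\star_\n F>1$ on a set of measure at least $1/2$. If $p'\ge\log h_{i+\lceil S_0\rceil}$, then $\|F\|_p\lesssim2^{-i}$. Taking the largest such $i$, we find
$$\|\Ss^\star_\n\|_{L^p\to L^{p,\infty}}\gtrsim\log_1(p')\qquad\text{as }p\to1 .$$
This holds for every increasing sequence in the Fourier case, and for every lacunary sequence of type II or III in the Walsh case. It confirms the conjecture in \cite[Section 5.2]{DP}. Type I has to be excluded, since there the norms are bounded.

\subsection{A sequence whose exact class is $L\log_2L$} For each $t$, take $t$ numbers $n=2^{d(n)}+m$, where $m$ is a shifted binary string $1010\dots1$ with $t$ ones, occupying an interval $J_n$ of digits. Within a group, let all $d(n)$ lie above all $J_n$. Let all the intervals $J_n$ and points $d(n)$, over all groups, be at mutual distance at least $3$.

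The resulting sequence is lacunary and not of type I. Each $V(n)$ lies in two intervals that miss all the other $V(n')$, so there is no $(2,5)$-formation. Thus the sequence is of type II.

For this sequence, convergence holds on all of $L\log_2L$. Repeat the proof of Proposition \ref{blocks} for $f=\sum_{i\ge a}f_i$, with the same $\tau$. Use separate epochs for each $i$, with threshold $2^{-i}$ and $R=8^i$. Only $k\in J_n$ contribute to $T_ng_{n,i}$. Outside a set of measure $O(2^{-i})$, and where $\tau=\infty$, there are two contributions:
\begin{itemize}
\item By \eqref{epoch}, the epoch containing $\min J_n$ contributes $\lesssim E_{\min J_n}\beta_i+2^{-i}$.
\item Later epochs contribute only if this one ends in $J_n$. At each point this happens for at most $R$ terms $n$, so \eqref{exp} bounds their contribution by $O(i2^{-i})$.
\end{itemize}
The sum over $i$ is $O(1)$, so again $|\{\Ws^\star_\n f>C\}|\lesssim c+2^{-a}$. Applying this to fixed multiples of the tails of a function in $L\log_2L$, and letting $a\to\infty$, gives convergence.

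Hence each of $L^1$, $L\log_2L$ and $\WW$ is the exact Walsh class of some lacunary sequence. We have not determined the exact class of every sequence of type II.

\subsection{Denser sequences} Theorem \ref{main}(c) shows that no Fourier subsequence admits a rearrangement invariant class larger than $\WW$, and part (a) shows that all sequences of finite order attain it. We do not characterize the sequences that attain it. The full sequence does not: divergence occurs in $\varphi(L)$ whenever $\varphi(t)=o(t\sqrt{\log t})$ \cite{Gab}, while convergence on $L\log L$ has been announced in \cite{OAI}. Neither result is used here.

\end{document}
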